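\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\mbC}{\mathbb C}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ex}[1]{{\langle #1\rangle}}
\newcommand{\DR}{\mathrm{DR}}
\def\d{{\partial}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Central invariants beyond the semisimple case]{Central invariants of bihamiltonian structures beyond the semisimple case}
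\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Dubrovin--Liu--Zhang and Carlet--Posthuma--Shadrin, a dispersive deformation of a semisimple bihamiltonian structure is determined by its genus one term, and every genus one term extends to all orders. We prove both statements for a class of non-semisimple structures with any number of components. It includes the even quantum cohomology of every smooth projective variety with nef canonical class whose dimension is $2$ or at least $4$. In dimension $3$ we prove a rigidity theorem instead. We also show that near a generic point of the simplest non-semisimple Dubrovin--Frobenius manifolds no approximation of finite order determines a deformation.
\end{abstract}


\maketitle

\section{Introduction}

The genus $0$ part of a homogeneous cohomological field theory (CohFT) is a Dubrovin--Frobenius manifold~\cite{Dub96}. Its loop space carries two compatible Poisson brackets of hydrodynamic type and a family of commuting flows, the \emph{principal hierarchy}. Dubrovin and Zhang~\cite{DZ98,DZ01} proposed to reach the higher genera by deforming these structures with a dispersion parameter~$\eps$, the coefficient of $\eps^{2g}$ being the contribution of genus~$g$. A central problem of their programme is to classify such deformations up to Miura transformations.

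\medskip

In the \emph{semisimple} case the answer is known. Dubrovin, Liu, and Zhang~\cite{LZ05,DLZ06} proved that a deformation is determined by its \emph{central invariants}, which are functions of one variable read off from the coefficient of~$\eps^2$. Carlet, Posthuma, and Shadrin~\cite{CPS18} proved that these functions can be arbitrary. So the approximation up to genus~$1$ contains all the information.

\medskip

Geometry supplies hierarchies without any semisimplicity assumption. Every CohFT has a double ramification (DR) hierarchy~\cite{Bur15}, which is equivalent to its Dubrovin--Zhang hierarchy~\cite{BLS24,BSS24}. A formula for the second bracket of the DR hierarchy was conjectured in~\cite{BRS21}. In the semisimple case it was proved in~\cite{BR24}, after the polynomiality of the second Dubrovin--Zhang bracket had been established in~\cite{LWZ21}. For an arbitrary homogeneous CohFT, Brauer and Buryak~\cite{BB21} proved the formula up to genus~$1$, where it involves only the Dubrovin--Frobenius manifold. One would like to know whether this genus~$1$ term still determines the whole structure.

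\medskip

Little is known about the classification without semisimplicity. The closest work is that of Della Vedova, Lorenzoni, and Savoldi~\cite{DLS16}, who computed the deformations up to order~$\eps^2$ of certain two-component structures. Examples to all orders have been obtained by lifting constructions, see~\cite{DLS16,CMS26}. We are not aware of a classification to all orders for a nowhere semisimple Dubrovin--Frobenius manifold.

\medskip

In this paper we give such a classification (Theorem~\ref{theorem:main}). Under a condition on the leading terms of the brackets at one point, there is exactly one central invariant for each \emph{distinct} eigenvalue of the pencil, whatever its multiplicity. Every choice of these invariants is realized by a unique deformation, and the principal hierarchy extends to it uniquely. Formal germs of semisimple structures are a special case. The same conclusions hold for the quantum cohomology of all varieties with nef canonical class of dimension $2$ or at least~$4$, and there we find the normal form. For threefolds with nef canonical class, a deformation that carries the principal hierarchy is trivial (Theorem~\ref{theorem:three}). Finally, some condition is necessary: Theorem~\ref{theorem:two} produces nontrivial deformations that begin in arbitrarily high genus.

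\medskip

We use the bihamiltonian cohomology in the form given in~\cite{Bar08,LZ13}, spectral sequences with a Koszul first differential as in~\cite{CPS18}, and the principle from Gelfand--Fuks theory that an inner grading acts by zero on cohomology~\cite{Fuk86}. The main step is to stratify loops by their order of contact with the locus where the bracket degenerates. Stratifications by degeneracy play a similar role for finite dimensional Poisson manifolds~\cite{MPS20}. Here transversal crossings give the central invariants, and a weight inequality excludes the contribution of tangencies. When the inequality fails, tangencies give new deformations.

\medskip

\begin{remark}
All results are formal, and we consider only deformations without a term linear in~$\eps$. We do not classify the deformations of arbitrary non-semisimple structures. In particular, Theorem~\ref{theorem:two} is an existence statement.
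\end{remark}

\medskip

\noindent{\bf Notations and conventions.}
\begin{enumerate}[ \textbullet]
\item A Greek index that occurs both above and below is summed over.

\smallskip

\item Derivatives in odd variables act from the left, and commutators are graded.
\end{enumerate}

\medskip

\section{Dubrovin--Frobenius manifolds}\label{section:Frobenius}

Let $\cO$ be a ring of functions of $u^1,\ldots,u^N$, by default $\mbC[[u^1,\ldots,u^N]]$. A \emph{Dubrovin--Frobenius manifold} has a constant metric $\eta$ and a commutative associative product $\circ$ with unit $e=\frac{\d}{\d u^1}$, whose structure constants $c^\alpha_{\beta\gamma}\in\cO$ come from the third derivatives of a potential. They do not depend on~$u^1$. It also has an Euler field $E=((1-q_\alpha)u^\alpha+r^\alpha)\frac{\d}{\d u^\alpha}$ with $q_1=0$, and a conformal dimension~$\delta$. With $\mu_\alpha:=q_\alpha-\frac{\delta}{2}$ we have
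\begin{gather}\label{eq:homogeneity}
(\mu_\alpha+\mu_\beta)\eta_{\alpha\beta}=0,\qquad E(c^\alpha_{\beta\gamma})=(q_\beta+q_\gamma-q_\alpha)c^\alpha_{\beta\gamma}.
\end{gather}
We put $\mu:=\mathrm{diag}(\mu_\alpha)$. A \emph{graded Frobenius algebra} is the special case where the structure constants are numbers and $r^\alpha=0$.

\begin{definition}
A Dubrovin--Frobenius manifold over $\cO=\cR[[u^1]]$ is called \emph{nef} if $\delta>1$, the numbers $q_2,\ldots,q_N$ are real and at least~$1$, and one of the following holds.
\begin{enumerate}[ (a)]
\item All $r^\alpha$ vanish and $\cR=\mbC[[u^2,\ldots,u^N]]$.

\smallskip

\item It is the even quantum cohomology of a smooth projective variety with nef canonical class. Here $\delta$ is the dimension and $r=c_1$. The ring $\cR$ consists of the formal sums $\sum p_{\beta,I}\,e^{\langle\beta,u\rangle}u^I$, where $\beta$ is an effective curve class modulo torsion or zero, $u^I$ is a monomial in the variables with $q_\alpha>1$, and $p_{\beta,I}$ is a polynomial in the variables with $q_\alpha=1$.
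\end{enumerate}
It is called \emph{exceptional} if $\delta=3$, or if $\delta$ is a rational number less than~$2$.
\end{definition}

Put $\deg_E u^\alpha:=1-q_\alpha$ and $\deg_E e^{\langle\beta,u\rangle}:=\langle\beta,c_1\rangle$. In the nef case every monomial of $\cR$ has $\deg_E\le 0$. Hence, by~\eqref{eq:homogeneity},
\begin{gather}\label{eq:triangular}
c^\alpha_{\beta\gamma}=0\quad\text{unless}\quad q_\alpha\ge q_\beta+q_\gamma,\qquad\quad\det(E\circ{}-\lambda)=(u^1-\lambda)^N.
\end{gather}
So a nef manifold is nowhere semisimple. We normalize the coordinates by $q_N=\delta$ and $\eta_{1N}=1$. The numbers $q_2,\ldots,q_{N-1}$ lie in $[1,\delta-1]$, and therefore $\delta<2$ is possible only for $N=2$.

\medskip

The Poincar\'e lemma holds in $\cR$ for any set of variables that contains all or none of those with $q_\alpha=1$. In case (b) this is because, for $\beta\ne 0$, some partial derivative acts bijectively on the polynomial multiples of $e^{\langle\beta,u\rangle}$.

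\medskip

\section{Bihamiltonian structures and their deformations}

\subsection{Local multivectors and the bihamiltonian cohomology}

We use the following standard formalism, see, e.g.,~\cite{LZ13}.
\begin{enumerate}[ \textbullet]
\item $\cA$ is the algebra of polynomials over $\cO$ in even variables $u^\alpha_n$, $n\ge 1$, and odd variables $\theta_{\alpha,n}$, $n\ge 0$. We set $u^\alpha_0:=u^\alpha$ and $\theta_\alpha:=\theta_{\alpha,0}$. The derivation $\d_x$ raises the index $n$ by one. The space of \emph{local multivectors} is $\Lambda:=\cA/\d_x\cA$, and the projection to it is denoted by $\int$.

\smallskip

\item $\cA^p_d$ and $\Lambda^p_d$ are the components with $p$ odd variables and $d$ derivatives. We call $m:=d-p$ the \emph{excess}, and denote the part of excess $m$ by a superscript $\ex{m}$.

\smallskip

\item An element $P\in\Lambda^p$ defines a derivation $D_P$ commuting with $\d_x$ by $D_Pu^\alpha=\frac{\delta P}{\delta\theta_\alpha}$ and $D_P\theta_\alpha=(-1)^p\frac{\delta P}{\delta u^\alpha}$. It induces the Schouten bracket $[P,\cdot]$ on $\Lambda$.

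\smallskip

\item A skewsymmetric operator $K$ corresponds to the bivector $P=\frac12\int\theta_\alpha K^{\alpha\beta}\theta_\beta$. It is \emph{Poisson} if $[P,P]=0$, and then $D_P^2=0$. It is of \emph{hydrodynamic type}, with metric $g$, if $K^{\alpha\beta}=g^{\alpha\beta}\d_x+\Gamma^{\alpha\beta}_\gamma u^\gamma_1$. In this case $D_P$ preserves the excess.
\end{enumerate}

\medskip

A \emph{bihamiltonian structure} will mean a pair $K_1,K_2$ of operators of hydrodynamic type such that $K_2-\lambda K_1$ is Poisson for all $\lambda$ and $\det g_1$ is invertible in~$\cO$. We denote their bivectors by $P_1,P_2$ and their differentials by $D_1,D_2$, and put $D_\lambda:=D_2-\lambda D_1$. A Dubrovin--Frobenius manifold has the bihamiltonian structure
\begin{gather}\label{eq:Frobenius pencil}
K_1^{\alpha\beta}=\eta^{\alpha\beta}\d_x,\qquad K_2^{\alpha\beta}=E^\gamma c^{\alpha\beta}_\gamma\d_x+\left(\tfrac12-\mu_\beta\right)c^{\alpha\beta}_\gamma u^\gamma_1,
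\end{gather}
which is preserved by the flows of the principal hierarchy~\cite{DZ01}.

\begin{definition}
A \emph{deformation} is a pair $P_a+\sum_{j\ge 2}\eps^jP_a^{[j]}$, $a=1,2$, of compatible Poisson bivectors, where $P_a^{[j]}\in\Lambda^2_{j+1}$. Two deformations are \emph{equivalent} if they are related by a Miura transformation $\exp(\sum_{j\ge 1}\eps^jD_{Y_j})$, where $Y_j\in\Lambda^1_j$. A flow $X\in\Lambda^1_1$ \emph{extends} to a deformation if some vector field $X+\sum_{j\ge 1}\eps^jX_j$, $X_j\in\Lambda^1_{j+1}$, preserves both deformed bivectors.
\end{definition}

The \emph{bihamiltonian cohomology} $BH^p_d$ is the cohomology of $D_2$ on $\ker D_1\subset\Lambda$ in bidegree $(p,d)$.

\medskip

\subsection{Admissible structures}

Let $\cO=\mbC[[u^1,\ldots,u^N]]$, and let $\lambda_1,\ldots,\lambda_s$ be the distinct roots of $\det(g_2(0)-\lambda g_1(0))$. If we give each coordinate a positive real order, and its vector field the opposite order, then every nonzero tensor has a part of lowest order.

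\begin{definition}
A bihamiltonian structure is called \emph{admissible} if for every $i$ there are formal coordinates and orders for which the lowest order part of $g_2-\lambda_ig_1$ is the direct sum of
\begin{enumerate}[ (1)]
\item a constant nondegenerate metric, possibly of size zero, and

\smallskip

\item the metric $E^\gamma c_\gamma^{\alpha\beta}$ of a graded Frobenius algebra that is either $\mbC$, or nef and not exceptional.
\end{enumerate}
\end{definition}

A semisimple structure has diagonal metrics $f^j$ and $u^jf^j$ in its canonical coordinates. It is admissible at every point where they are distinct: give order $2$ to $u^i-\lambda_i$ and order $1$ to the other coordinates. For Dubrovin--Frobenius manifolds there is a criterion in terms of linear algebra at the origin.

\begin{lemma}\label{lemma:criterion}
Suppose that $E\circ$ is diagonalizable at the origin. Let $V_i$ be its eigenspaces, which are ideals, let $e_i\in V_i$ be their units, and let $\mu^{(i)}\colon V_i\to V_i$ be the diagonal blocks of~$\mu$. Then $Q_i:=\mu^{(i)}-(\mu^{(i)}e_i)\circ$ is a derivation of $V_i$. The structure~\eqref{eq:Frobenius pencil} is admissible if, whenever $\dim V_i>1$, the operator $Q_i$ is diagonalizable with kernel $\mbC e_i$, its other eigenvalues are real and at least $1$, and the largest one $\delta_i$ is neither $3$ nor a rational number less than~$2$.
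\end{lemma}
\begin{proof}
By Hertling's theorem~\cite[Theorem~2.11]{Her02}, whose proof applies to formal germs, the decomposition $\bigoplus V_i$ extends to a decomposition of the manifold, with its product and Euler field, into a direct product. The factors are orthogonal for $\eta$. Let $z$ be coordinates on the $i$-th factor and $y$ coordinates on the others.

The $i$-th component of $E-\lambda_ie$ is an Euler field vanishing at $z=0$. So its linear part is $1-Q$ for a derivation $Q$ of $V_i$. Restricting the differential of the form $\eta(E-\lambda_ie,\cdot)$ to $V_i$ gives $2\mu^{(i)}=Q-Q^*$. Since $Q$ is a derivation, $Q+Q^*$ is the multiplication by $Q^*e_i$. Thus $Q-\mu^{(i)}$ is a multiplication operator, and $Qe_i=0$ implies $Q=Q_i$.

Choose the $z^\alpha$ so that $Q$ is diagonal, with eigenvalues $q'_\alpha$. For $\dim V_i=1$ put $\delta_i:=0$. The socle of the Frobenius algebra $V_i$ is its part of degree $\delta_i$. Therefore the part of $\eta$ that pairs degrees with sum $\delta_i$ is nondegenerate, and at the origin $c^{\alpha\beta}_\gamma=0$ unless $q'_\alpha+q'_\beta\ge q'_\gamma+\delta_i$. Give order $1$ to $y$ and order $2+\kappa(\delta_i-q'_\alpha)$ to $z^\alpha$, where $\kappa>0$ is small. The lowest order of $g_2-\lambda_ig_1$ is then $-2$. It is attained by the constant part of the $y$-block and by the linear terms of the $z$-block with $q'_\alpha+q'_\beta=q'_\gamma+\delta_i$, as required.
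\end{proof}

For example, let $Y$ be a projective holomorphic symplectic variety, such as a K3 surface. By the product formula~\cite{Beh99}, the even quantum cohomology of $Y\times\mbP^n$ at the origin is $H^{\mathrm{even}}(Y)[h]/(h^{n+1}-1)$, and $E=(n+1)h$ there. Each of the $n+1$ eigenspaces is $H^{\mathrm{even}}(Y)$ with its usual grading, so the lemma applies.

\medskip

\subsection{The classification theorems}

For a nef manifold we put $s:=1$ and $\lambda_1:=0$.

\begin{theorem}\label{theorem:main}
Consider an admissible bihamiltonian structure, or the structure of a nef Dubrovin--Frobenius manifold that is not exceptional.
\begin{enumerate}[ (1)]
\item We have $BH^2_3\cong\bigoplus_{i=1}^s\mbC[[\lambda-\lambda_i]]$. All other groups $BH^p_d$ with $1\le p\le 3$ and $d>p$ vanish.

\smallskip

\item The class of the coefficient of $\eps^2$ gives a bijection between the equivalence classes of deformations and $BH^2_3$.

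\smallskip

\item Every flow in $\Lambda^1_1$ that preserves $P_1$ and $P_2$ extends uniquely to every deformation, and the extended flows commute.

\smallskip

\item In the nef case every deformation is equivalent to exactly one pair of the form
\begin{gather}\label{eq:normal form}
K_1^{\alpha\beta},\qquad K_2^{\alpha\beta}+\eps^2\delta^\alpha_N\delta^\beta_N\,\d_x\circ\left(f\d_x+\tfrac12f_x\right)\circ\d_x,\qquad f\in\mbC[[u^1]].
\end{gather}
\end{enumerate}
\end{theorem}

We call the $s$ series from Part 1 the \emph{central invariants}. By~\cite{BB21}, for any homogeneous CohFT the operators $K_1^\DR,K_2^\DR$ of~\cite{BRS21} form a deformation of~\eqref{eq:Frobenius pencil} modulo $\eps^4$, and it depends only on the genus~$0$ part. This gives the following statement.

\begin{corollary}
Suppose that the bihamiltonian structure of a homogeneous CohFT in genus~$0$ is admissible. Then there is a deformation with the same genus~$1$ term as $K_1^\DR,K_2^\DR$, and the principal hierarchy extends to it. Up to a Miura transformation, the resulting bihamiltonian hierarchy is unique and is determined by the Dubrovin--Frobenius manifold.
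\end{corollary}

If the manifold is nef, the formulas of~\cite{BB21} give $f=\frac{N(3-\delta)}{24}$. Compare this with the computation of the DR hierarchy for varieties with nonpositive first Chern class in~\cite{BDGR20}. Two-component deformations that terminate at $\eps^2$, like~\eqref{eq:normal form}, appear in~\cite{DLS16}.

\medskip

The next two theorems describe what happens outside the assumptions of Theorem~\ref{theorem:main}.

\begin{theorem}\label{theorem:three}
For a nef manifold with $\delta=3$ we have $BH^2_d\ne 0$ for all $d\ge 3$. However, if the flow $u_t=u\circ u_x$ of the principal hierarchy extends to a deformation, then this deformation is equivalent to the trivial one.
\end{theorem}

\begin{theorem}\label{theorem:two}
Consider the manifold with potential $\frac12v^2w$ and Euler field $v\frac{\d}{\d v}+(1-\delta)w\frac{\d}{\d w}$, where $\delta\in\mbC\setminus\mbZ$.
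\begin{enumerate}[ (1)]
\item Over $\mbC[[v,w-1]]$ we have $BH^2_{2g+1}\ne 0$ for all $g\ge 2$. For every $g\ge 6$ there is a deformation that equals the trivial one modulo $\eps^{2g}$ and is not equivalent to it.

\smallskip

\item Over $\mbC[[v,w]]$, for rational $\delta\in(1,2)$, we have $BH^2_{2g+1}\ne 0$ for infinitely many $g$.
\end{enumerate}
\end{theorem}

In particular, a nef manifold has $BH^2_d=0$ for all $d\ge 4$ if and only if it is not exceptional. The proofs are in Sections~\ref{section:main proof} and~\ref{section:other proofs}.

\medskip

\section{Extending the space of differential polynomials by poles}

This section collects the lemmas needed for all three theorems. The first is a form of Getzler's theorem~\cite{Get02} with coefficients.

\begin{lemma}\label{lemma:invertible}
Let $D$ be the differential of a Poisson operator of hydrodynamic type over $\cO$ or $\cO[\lambda]$, with metric $g$. Let $M$ be a module over this ring with a compatible action of the $\frac{\d}{\d u^\alpha}$, on which $\det g$ acts bijectively. Then $(\cA^{\ex m}\otimes_\cO M,D)$ is acyclic for $m>0$. For $m=0$ the substitution $du^\alpha\mapsto Du^\alpha$ identifies its cohomology with the de Rham cohomology of~$M$.
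\end{lemma}
\begin{proof}
Since $g$ is invertible, we may replace the generators $\theta_{\alpha,n+1}$ by $\omega^\alpha_n:=Du^\alpha_n$, $n\ge 0$. Then $D\omega^\alpha_n=0$, and by its bidegree $D\theta_\alpha$ is a combination of the products $\theta_\beta\omega_0^\gamma$ and $u^\gamma_1\theta_\beta\theta_\nu$. Filter by the number of factors $\theta_\alpha$. The associated graded complex is the tensor product of $M[\omega^\alpha_0,\theta_\alpha]$ with the polynomial de Rham complex in the variables $u^\alpha_n$, $n\ge 1$. The second factor has cohomology $\mbC$. In the first factor the excess is minus the number of $\theta$'s, and the part without them is the de Rham complex of $M$.
\end{proof}

\medskip

Put $\cH^{p,m}:=\bigoplus_{i=1}^sH^p(\cA^{\ex m}[[\lambda-\lambda_i]],D_\lambda)$. Part 1 of the next lemma is from~\cite{Get02,Bar08,LZ13}.

\begin{lemma}\label{lemma:reduction}
Let $m\ge 1$.
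\begin{enumerate}[ (1)]
\item The complex $(\Lambda^{\ex m},D_1)$ is acyclic. If $a\in\Lambda^{\ex m}[\lambda]$ and $D_\lambda a$ does not depend on $\lambda$, then $a$ differs from a $\lambda$-independent element of $\ker D_1$ by a $D_\lambda$-coboundary. Hence $BH^p_{p+m}=H^p(\Lambda^{\ex m}[\lambda],D_\lambda)$.

\smallskip

\item For $p\ge 1$ there is an exact sequence
\begin{gather}\label{eq:sequence}
\cH^{p,m-1}\xrightarrow{\d_x}\cH^{p,m}\to BH^p_{p+m}\to\cH^{p+1,m-1}\xrightarrow{\d_x}\cH^{p+1,m}.
\end{gather}
\end{enumerate}
\end{lemma}
\begin{proof}
The acyclicity follows from Lemma~\ref{lemma:invertible} with $M=\cO$ and the exact sequence
$$
0\to\cA/\mbC\xrightarrow{\d_x}\cA\to\Lambda\to 0.
$$
If $a_n\lambda^n$ is the top term of $a$, then $D_1a_n=0$. For $n>0$ write $a_n=D_1b$ and add $D_\lambda(\lambda^{n-1}b)$ to $a$. This lowers $n$, and Part 1 follows.

The same exact sequence gives~\eqref{eq:sequence} with $H^p(\cA^{\ex m}[\lambda])$ in place of $\cH^{p,m}$. To compare these groups, put $\widehat\cO:=\prod_i\cO[[\lambda-\lambda_i]]$ and $\Pi:=\det(\lambda-g_1^{-1}g_2)$. The element $\Pi$ is not a zero divisor in $\widehat\cO$, and $\cO[\lambda]/(\Pi)=\widehat\cO/(\Pi)$. For power series this follows from Hensel's lemma and Weierstrass division, and in the nef case it follows from~\eqref{eq:triangular}. So $\Pi$ acts bijectively on $M:=\widehat\cO/\cO[\lambda]$. By the Poincar\'e lemma, the de Rham cohomology of $M$ lies in degree zero and comes from the constants of $\widehat\cO$. Now Lemma~\ref{lemma:invertible} shows that $H^p(\cA^{\ex m}[\lambda])=\cH^{p,m}$ for $p\ge 1$ and $m\ge 0$.
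\end{proof}

\medskip

Consider now a Dubrovin--Frobenius manifold. Put
$$
D:=D_2,\qquad \theta^\alpha_n:=\eta^{\alpha\beta}\theta_{\beta,n},\qquad v_n:=u^1_n,\qquad \vt_n:=\theta^1_n,\qquad \rho:=\tfrac{1-\delta}{2},\qquad R:=\tfrac12+\mu.
$$
We omit the index $n=0$. The diagonal entries of $R$ are $R_\alpha=q_\alpha+\rho$. In vector notation, formula~\eqref{eq:Frobenius pencil} gives
\begin{gather}\label{eq:D}
Du=E\circ\theta_x+u_x\circ R\theta,\qquad D\theta=(R\theta)\circ\theta_x.
\end{gather}
For the second formula one uses that $\Gamma^{\alpha\beta}_\gamma du^\gamma$ is closed and that $\d_\gamma g^{\alpha\beta}=\Gamma^{\alpha\beta}_\gamma+\Gamma^{\beta\alpha}_\gamma$. Together they imply $\frac{\delta P_2}{\delta u^\gamma}=\Gamma^{\beta\alpha}_\gamma\theta_\alpha\theta_{\beta,1}$.

\begin{lemma}\label{lemma:homotopy}
We have $[D,\frac{\d}{\d\vt}]=\rho\,\d_x$. The derivation $W:=[D,\frac{\d}{\d\vt_1}]$ is given by
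$$
Wu^\alpha_n=\d_x^nE^\alpha+n\rho\,u^\alpha_n,\qquad W\theta^\alpha_n=((n-1)\rho-q_\alpha)\theta^\alpha_n.
$$
\end{lemma}
\begin{proof}
The variable $\vt$ is the component of $\theta$ along the unit. So it enters $Du$ through $E\vt_1+\rho u_x\vt$. It enters $D\theta$ through $\rho\vt\theta_x$ in the first factor and through $(R\theta)\vt_1$ in the second. Apply $\d_x^n$ and differentiate with respect to $\vt$ or $\vt_1$.
\end{proof}

\medskip

For the rest of the section the manifold is nef or is one of those in Theorem~\ref{theorem:two}. Then $\rho\ne 0$, $\det g_2$ is a nonzero constant multiple of $v^N$, and
\begin{gather}\label{eq:Dv}
Dv=v\vt_1+\rho v_1\vt,\qquad D\vt=\rho\vt\vt_1.
\end{gather}
The shift $v\mapsto v+\lambda$ turns $D_\lambda$ into $D$, and $\d_x$ acts by zero on cohomology by Lemma~\ref{lemma:homotopy}. So~\eqref{eq:sequence} becomes
\begin{gather}\label{eq:short sequence}
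0\to H^p(\cA^{\ex m},D)[[\lambda]]\to BH^p_{p+m}\to H^{p+1}(\cA^{\ex{m-1}},D)[[\lambda]]\to 0.
\end{gather}
Introduce the following complexes with differential $D$:
$$
\cB:=\cA[v^{-1}]/\cA,\qquad \cC:=\cB[v_1^{-1}]\supset\cB.
$$
By Lemma~\ref{lemma:invertible}, in nonnegative excess the cohomology of $\cA[v^{-1}]$ has the basis $1$, $\frac{Dv}{v}$. Hence
\begin{gather}\label{eq:A and B}
H^p(\cA^{\ex m})\cong H^{p-1}(\cB^{\ex m})\quad\text{if $m>0$, or if $m=0$ and $p\ge 3$}.
\end{gather}

\medskip

We filter $\cC$ by the exponent $b$ of $v_1$. Let $\ell$ be the total degree of a monomial in $v,v_1,v_2,\ldots$. A monomial of $\cC^p_d$ contains a negative power of $v$ and at most $\frac{d-b}{2}$ factors $v_n$ with $n\ge 2$. Therefore
\begin{gather}\label{eq:inequality}
2\ell+2-d\le b\le d.
\end{gather}
Call the variables $u^\alpha_n$ and $\theta^\alpha_n$ \emph{resonant} if $n+R_\alpha=0$ and $(\alpha,n)\ne(1,1)$.

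\begin{lemma}\label{lemma:first page}
The differential $D$ raises $b$ by at most one. The cohomology of $\cC$ with respect to the part that raises $b$ is identified with the space spanned by the elements
\begin{gather}\label{eq:first page}
\frac{\vt}{v}\,v_1^b\,\vt_1^i\,\phi,\qquad b\in\mbZ,\quad i\in\{0,1\},
\end{gather}
where $\phi$ depends only on the resonant variables. If $\delta\ne 3$ and $\phi$ is a monomial with $|\phi|$ factors, then $W$ multiplies~\eqref{eq:first page} by $(1+\rho)(m+|\phi|)$, where $m$ is the excess of~\eqref{eq:first page}.
\end{lemma}
\begin{proof}
The variables $v_n$ occur on the right-hand sides of~\eqref{eq:D} only through the terms $v\theta_x+v_1R\theta$ of $Du$. So the part of $D$ that raises $b$ is
$$
v_1\sum_{(\alpha,n)\ne(1,1)}(n+R_\alpha)\theta^\alpha_n\frac{\d}{\d u^\alpha_n}.
$$
Up to invertible factors, this is the de Rham differential in the nonresonant variables other than $v_1$. In the variable $v$ it acts on $v^{-1}\mbC[v^{-1}]$ and leaves the class $\frac{\vt}{v}$. In the other variables the Poincar\'e lemma applies.

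Let $\delta\ne 3$. Then the coordinates with $q_\alpha=1$ are not resonant. For a resonant pair $q_\alpha=-n-\rho$. So the eigenvalues of $W$ on $u^\alpha_n$, $\theta^\alpha_n$, $v_1$, $\vt_1$, $\frac{\vt}{v}$ are $1+\rho$ times $n+1$, $n$, $1$, $0$, $-1$. The excesses of these elements are $n$, $n-1$, $1$, $0$, $-1$.
\end{proof}

\medskip

In the nef case put $\deg_Eu^\alpha_n:=1-q_\alpha$ and $\deg_E\theta^\alpha_n:=-q_\alpha$, and define the \emph{weight} of a monomial to be $\deg_E+\rho m$. It is preserved by $D$, because of~\eqref{eq:homogeneity}. Denote by $\cB_0$ and $\cC_0$ the parts of weight zero.

\begin{lemma}\label{lemma:weight}
Consider a nef manifold for which $\delta\ge 2$ or $\delta$ is irrational, and let $m\ge 0$. Then the filtration of $\cC_0$ by $b$ is finite in each bidegree. The map $H^p(\cB^{\ex m})\to H^p(\cC_0^{\ex m})$ is bijective for $p\le 2$ and injective for $p=3$.
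\end{lemma}
\begin{proof}
The operator $W$ is the multiplication by the weight, plus, in case (b), the derivative of the polynomials $p_{\beta,I}$ along $r$. So it is invertible on the complement of $\cB_0$. By Lemma~\ref{lemma:homotopy} this complement is acyclic.

All factors other than the $v_n$ have $\deg_E\le 0$. Hence a monomial of weight zero has $\ell\ge\deg_E=\frac{\delta-1}{2}m$. Since $d=m+p$, inequality~\eqref{eq:inequality} gives
\begin{gather}\label{eq:key inequality}
(\delta-2)m+2-p\le b\le m+p.
\end{gather}
This proves the finiteness. We claim that $(\delta-2)m\ge 0$. This is clear for $\delta\ge 2$. If $\delta<2$, then $N=2$, and the weight equals $k+(1-\delta)(n+\frac m2)$, where $k\in\mbZ$ and $n$ is the number of factors $u^2_j$ and $\theta^2_j$. For irrational $\delta$ it can vanish only if $m=0$.

Thus $b\ge 0$ for $p\le 2$. This means that the complexes $\cB_0^{\ex m}\subset\cC_0^{\ex m}$ coincide for $p\le 2$, which implies the lemma.
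\end{proof}

\medskip

\section{Proof of Theorem~\ref{theorem:main}}\label{section:main proof}

We say that the differential of a Poisson operator of hydrodynamic type has \emph{property $(*)$} if, for $m\ge 0$ and $p\le 4$,
$$
H^p(\cA^{\ex m})=\begin{cases}\mbC,&\text{if $m=0$ and $p\in\{0,3\}$},\\0,&\text{otherwise}.\end{cases}
$$
The proof has four steps.

\medskip

\noindent{\it\underline{Step 1}}. We show that $D$ has property $(*)$ for a nef manifold that is not exceptional, and that $H^3(\cA^{\ex 0})$ is spanned by $\vt\vt_1\vt_2$.

We have $1+\rho\ne 0$. So by Lemma~\ref{lemma:first page} an element~\eqref{eq:first page} of weight zero and excess $m\ge 0$ has $m=|\phi|=0$. There are two such elements:
$$
\xi_1=\frac{v_1}{v}\vt,\qquad\xi_2=\frac{v_1}{v}\vt\vt_1.
$$
By~\eqref{eq:Dv}, in $\cA[v^{-1}]$ we have
$$
\frac{Dv}{v}=\vt_1+\rho\xi_1,\qquad D\xi_2=\d_x\left(\frac{Dv}{v}\right)\vt\vt_1=\vt\vt_1\vt_2.
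$$
Hence both elements are cocycles in $\cB$, and they form a basis of the cohomology of $\cC_0$ in nonnegative excess. By Lemma~\ref{lemma:weight} they also form a basis of the cohomology of $\cB$ for $m\ge 0$ and $p\le 3$. In the long exact sequence of $\cA\subset\cA[v^{-1}]$ the class $\frac{Dv}{v}$ maps to $\rho\xi_1$, and $\xi_2$ maps to $\vt\vt_1\vt_2$. This proves the claim.

Property $(*)$ also holds for the algebra $\mbC$. Here $\rho=\frac12$, and the kernel of $W$ is spanned by $1$, $\vt_1$, $\vt\vt_2$, $\vt\vt_1\vt_2$, with $D\vt_1=\frac12\vt\vt_2$.

\medskip

\noindent{\it\underline{Step 2}}. We prove Part 1. In the nef case it follows from Step 1 and~\eqref{eq:short sequence}. So consider an admissible structure.

We use a standard fact, proved by successive approximation. Let a complex be, in each degree, a product of components indexed by a discrete set of orders that is bounded below. Let its differential be $D^0$ plus terms that raise the order. If $H^p(D^0)=0$, then $H^p=0$. If $H^{p-1}(D^0)=H^{p+1}(D^0)=0$, then the graded space associated with $H^p$ is $H^p(D^0)$.

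Fix $i$, put $g:=g_2-\lambda_ig_1$, and choose coordinates and orders $o_\alpha$ as in the definition of admissibility. Let $g^0$ be the lowest order part of $g$ and let $o$ be its order. The coefficients of the Poisson operator $K_2-\lambda_iK_1$ satisfy
$$
2g^{\alpha\nu}\Gamma^{\beta\gamma}_\nu=g^{\alpha\nu}\d_\nu g^{\beta\gamma}+g^{\beta\nu}\d_\nu g^{\alpha\gamma}-g^{\gamma\nu}\d_\nu g^{\alpha\beta}.
$$
Since $\det g^0\ne 0$, the lowest order part of this operator is the Poisson operator of the metric $g^0$. Give order $o_\alpha$ to $u^\alpha_n$ and order $-o_\alpha-o$ to $\theta_{\alpha,n}$. Then $D_{\lambda_i}$ equals the differential $D^0$ of that operator, plus terms that raise the order.

On polynomials, the complex with differential $D^0$ is the tensor product of the complexes of a constant metric and of a graded Frobenius algebra. The cohomology of the first factor is the exterior algebra on its variables $\theta_\alpha$, each of excess $-1$. The second factor is graded by the degree in the variables $u^\alpha_n$, so Step 1 gives property $(*)$ for it. By the K\"unneth formula $D^0$ has property $(*)$. By the fact above, so does $D_{\lambda_i}$.

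Apply the same fact to the powers of $\lambda-\lambda_i$ in $\cA[[\lambda-\lambda_i]]$. We obtain $\cH^{3,0}\cong\bigoplus_i\mbC[[\lambda-\lambda_i]]$, while the other groups $\cH^{p,m}$ with $1\le p\le 4$ and $m\ge 0$ vanish. Now~\eqref{eq:sequence} gives Part 1.

\medskip

\noindent{\it\underline{Step 3}}. Parts 2 and 3 follow from Part 1 as in the semisimple case. By Lemma~\ref{lemma:reduction}, the bivector $P_2^{[2]}-\lambda P_1^{[2]}$ defines a class in $BH^2_3$. It is an invariant, because the term $Y_1$ of an equivalence preserves $P_1$ and $P_2$. Since $D_1$ is acyclic, we may assume that $P_1$ is undeformed. A deformation is then a solution of
$$
D_1P_2^{[j]}=0,\qquad D_2P_2^{[j]}=-\frac12\sum_{i=2}^{j-2}[P_2^{[i]},P_2^{[j-i]}],\qquad j\ge 2.
$$
The obstruction to finding $P_2^{[j]}$ lies in $BH^3_{j+2}=0$. So every class in $BH^2_3$ is realized. If two solutions agree below order $j$, then their difference in order $j$ has a class in $BH^2_{j+1}$. If this class vanishes, then the difference is $D_2Y$ with $D_1Y=0$, and one of the transformations $\exp(\pm\eps^jD_Y)$ removes it. As $BH^2_{j+1}=0$ for $j\ge 3$, Part 2 is proved.

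To extend a flow, take $X_1=0$. The obstruction to finding $X_j$ for $j\ge 2$ lies in $BH^2_{j+2}=0$. The first nonzero term of the difference of two extensions, or of the commutator of two extended flows, would lie in some $BH^1_d$ with $d\ge 2$. This proves Part 3.

\medskip

\noindent{\it\underline{Step 4}}. We have $\vt=\theta_N$. So the correction term in~\eqref{eq:normal form} corresponds to the bivector $\omega=-\frac12\int f(v)\vt_1\vt_2$. Using $D_1v=\vt_1$ and~\eqref{eq:Dv} we compute
$$
D_1(f\vt_1\vt_2)=0,\qquad D_2(f\vt_1\vt_2)=\rho\,\d_x(f\vt\vt_1\vt_2).
$$
Also $[\omega,\omega]=0$, because $\omega$ contains neither $u^N$ nor the odd variable conjugate to $v$. Hence~\eqref{eq:normal form} is a deformation. Its image under the last map of~\eqref{eq:short sequence} is the class of $-\frac{\rho}{2}f(\lambda+v)\vt\vt_1\vt_2$. The terms with positive powers of $v$ have nonzero weight and are exact. Thus the central invariant is $-\frac\rho2f(\lambda)$, and Part 4 follows from Part 2. \qed

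\medskip

\section{Proofs of Theorems~\ref{theorem:three} and~\ref{theorem:two}}\label{section:other proofs}

\subsection{Proof of Theorem~\ref{theorem:three}}

Here $\rho=-1$, and the resonant variables are the $u^\alpha$ and $\theta^\alpha$ with $q_\alpha=1$.

\medskip

\noindent{\it\underline{Step 1}}. We compute the spectral sequence of $\cC_0$. By Lemma~\ref{lemma:first page} its first page is $S\oplus\vt_1S$, where $S$ consists of the elements~\eqref{eq:first page} of weight zero with $i=0$. Since $d=b+i$, the only possible differential is the one that preserves $b$, and it maps $S$ to $\vt_1S$. By Lemma~\ref{lemma:homotopy} it equals $\vt_1W$.

On $S$ the operator $W$ is the derivative of the polynomial coefficients along $r$. It is zero if $r=0$ and surjective otherwise. In both cases the last page is a subspace of the first page, and it contains all the elements $v_1^b\vt/v$. By Lemma~\ref{lemma:weight}, \eqref{eq:A and B}, and~\eqref{eq:short sequence}, this gives $BH^2_{b+1}\ne 0$ for $b\ge 2$.

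\medskip

\noindent{\it\underline{Step 2}}. We show that the flow $X$ given by $u_t=u\circ u_x$ acts injectively on $BH^2_d$ for $d\ge 3$.

We have $D_Xu=u\circ u_x$ and $D_X\theta=u\circ\theta_x$. The derivation $D_X$ commutes with $D$ and preserves the weight. The part of it that raises $b$ is $v_1L$, where $L$ is the derivation with
$$
Lv_1=v_1,\qquad Lu^\alpha_n=(n+1)u^\alpha_n\quad\text{for }(\alpha,n)\ne(1,1),\qquad L\theta^\alpha_n=n\theta^\alpha_n.
$$
On an element~\eqref{eq:first page} of degree $d$, it acts by applying $d-1+\sum_{q_\alpha=1}u^\alpha\frac{\d}{\d u^\alpha}$ to $\phi$. For $d\ge 2$ this operator is injective. This is clear on power series, and on $p\,e^{\langle\beta,u\rangle}$ with $\beta\ne 0$ it raises the degree of the polynomial $p$ by exactly one.

By Step 1, $D_X$ is therefore injective on the cohomology of $\cC_0$ in degrees $d\ge 2$. By Lemma~\ref{lemma:weight} and~\eqref{eq:A and B}, it is injective on $H^2(\cA^{\ex m})$ and $H^3(\cA^{\ex{m-1}})$ for $m\ge 1$. The shift $v\mapsto v+\lambda$ changes $D_X$ by $\lambda\d_x$, which acts by zero on cohomology. So the claim follows from~\eqref{eq:short sequence}.

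\medskip

\noindent{\it\underline{Step 3}}. Suppose that $X$ extends to a deformation. We may assume that $P_1$ is undeformed. Let $\eps^jP_2^{[j]}$ be the first nonzero correction to $P_2$. In order $\eps^j$ we get
$$
[X_j,P_1]=0,\qquad[X,P_2^{[j]}]+[X_j,P_2]=0.
$$
So $X$ annihilates the class of $P_2^{[j]}$ in $BH^2_{j+1}$. By Step 2 this class is zero, and the term can be removed by a Miura transformation. Induction on $j$ completes the proof. \qed

\medskip

\subsection{Proof of Theorem~\ref{theorem:two}}

Now $u^2=w$ and $R_2=\frac{1+\delta}{2}$. For a monomial, let $k$ be $\ell$ minus the number of factors $\theta^2_n$. This grading is preserved by $D$. It is additive under the Schouten bracket, because $\theta^2$ is conjugate to $v$.

\medskip

\noindent{\it\underline{Step 1}}. We reduce the computation to the complex $\cQ:=\cC/\cB$, which describes the loops tangent to the locus $v=0$.

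Since $\ell\ge k$, inequality~\eqref{eq:inequality} shows that the filtration of $\cC$ is finite for fixed $k,p,d$. There are no resonant variables, as $\delta\notin\mbZ$. By Lemma~\ref{lemma:first page}, for $m>0$ the operator $W$ is invertible on the first page, and hence on the cohomology of $\cC^{\ex m}$. It is homotopic to zero, so $\cC^{\ex m}$ is acyclic. With~\eqref{eq:A and B} this gives
\begin{gather}\label{eq:A and Q}
H^{p+2}(\cA^{\ex m})\cong H^p(\cQ^{\ex m}),\qquad m>0.
\end{gather}

\medskip

\noindent{\it\underline{Step 2}}. We compute the cohomology of $\cQ':=\cQ[v_2^{-1}]$.

A monomial of $\cQ'$ contains $v^{-a}v_1^{-a'}v_2^c$ with $a,a'\ge 1$. The number $d-2\ell$ is at least $2a+a'$ plus the number of factors $v_n$ with $n\ge 3$, and $k\le\ell\le k+p$. So the filtration by $c$ is finite for fixed $k,p,d$. By~\eqref{eq:D}, the part of $D$ that raises $c$ is
$$
\frac{v_2}{2}\Bigg(\sum_{n\ge 1,\,n\ne 2}n(n-\delta)\,\vt_{n-1}\frac{\d}{\d v_n}+\sum_{n\ge 1}n(n+\delta)\,\theta^2_{n-1}\frac{\d}{\d w_n}\Bigg).
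$$
All coefficients are nonzero, so its cohomology is spanned by the elements
$$
h(w)\,\frac{v_2^c}{v^av_1}\,\vt\,\vt_1^i,\qquad i\in\{0,1\},
$$
which have $p=1+i$, $m=2c-2$, and $k=c-a-1$. As $m$ determines $c$, the only further differential is $\vt_1W$. It acts on $h$ as
\begin{gather}\label{eq:ODE}
(1-\delta)\left(w\frac{d}{dw}+c-1\right)+k.
\end{gather}

A monomial of $\cQ'/\cQ$ has $c\le -1$. Hence $d-3\ell\ge 3a+2a'-c\ge 6$, and so $m\ge 3k+6-p$. Therefore, for $m\le 3k+4$, the complexes $\cQ$ and $\cQ'$ coincide for $p\le 1$. Using~\eqref{eq:A and Q} we conclude that, in the part of degree $k$,
\begin{gather}\label{eq:range}
H^3(\cA^{\ex m})\cong H^1(\cQ'^{\ex m}),\qquad H^4(\cA^{\ex m})\hookrightarrow H^2(\cQ'^{\ex m}),\qquad\text{if }0<m\le 3k+4.
\end{gather}

\medskip

\noindent{\it\underline{Step 3}}. Take $a=1$ and $c=g\ge 2$. Then $m=2g-2$ and $k=g-2$ satisfy the inequalities in~\eqref{eq:range}. The operator~\eqref{eq:ODE} annihilates $w^\nu$, where
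$$
\nu=\frac{(g-2)(2-\delta)}{\delta-1}-1.
$$
This function always belongs to $\mbC[[w-1]]$. For rational $\delta\in(1,2)$ it belongs to $\mbC[[w]]$ for infinitely many $g$. In these cases $H^3(\cA^{\ex{2g-2}})$ has a nonzero class with $k=g-2$, and $BH^2_{2g+1}\ne 0$ by~\eqref{eq:short sequence}.

\medskip

\noindent{\it\underline{Step 4}}. It remains to extend this class to a deformation over $\mbC[[v,w-1]]$ when $g\ge 6$.

The operator~\eqref{eq:ODE} is surjective on $\mbC[[w-1]]$. So the cohomology of $\cQ'$ occurs only for $p=1$ and even $m$. By~\eqref{eq:range}, for even $j$ with $4\le j\le 3k$, the groups $H^3(\cA^{\ex{j-1}})$ and $H^4(\cA^{\ex{j-2}})$ vanish in degree $k$. Hence so does $H^3(\Lambda^{\ex{j-1}},D)$.

Since $\d_x$ acts by zero on cohomology, the class from Step 3 lifts to a $D$-cocycle $\omega_1\in\Lambda^2_{2g+1}$ with $k=g-2$. We look for a Poisson bivector $P_2+\sum_{n\ge 1}\eps^{2gn}\omega_n$, where $\omega_n\in\Lambda^2_{2gn+1}$ has $k=n(g-2)$. The obstruction to finding $\omega_n$ lies in the group just considered, with $j=2gn$. For $g\ge 6$ we have $j\le 3k$, so all the $\omega_n$ exist.

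Being homogeneous, each $\omega_n$ is a polynomial in $v$. The substitution $v\mapsto v-\lambda$ thus gives a Poisson deformation of $P_2-\lambda P_1$ with coefficients in $\Lambda[\lambda]$. Suppose that its correction terms of order less than $j$ do not depend on $\lambda$. Then the Jacobi identity shows that $D_\lambda$ of the term of order $j$ does not depend on $\lambda$ either. By Lemma~\ref{lemma:reduction}, a transformation $\exp(\eps^jD_Y)$ with $Y\in\Lambda^1_j[\lambda]$ makes this term independent of $\lambda$. By induction we obtain a deformation of $(P_1,P_2)$ that begins in order $\eps^{2g}$ with a nonzero class in $BH^2_{2g+1}$.

Suppose that it is obtained from the trivial deformation by a Miura transformation. If the first term $\eps^jY_j$ of this transformation has $j<2g$, then $Y_j$ preserves $P_1$ and $P_2$, and we can remove it by composing with $\exp(-\eps^jD_{Y_j})$. So we may assume that the transformation begins in order $\eps^{2g}$. Then the class in $BH^2_{2g+1}$ is zero, which is a contradiction. \qed

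\medskip

\begin{remark}
For $k=1$ and $h=1$, the range in~\eqref{eq:range} allows $c=3$ and $c=4$, and~\eqref{eq:ODE} gives $\delta=\frac32$ and $\delta=\frac43$. The field $v$ then has conformal weight $\rho^{-1}=-4$ or $-6$. This agrees with the known abelian extensions of the Virasoro conformal algebra in these two weights~\cite{BKV99}.
\end{remark}

\end{document}
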